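\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\T{{\cal T}}
\def\Tb{\overline{\cal T}}
\def\Tin{{\cal T}_{\infty}}
\def\Tbin{\overline{\cal T}_{\infty}}
\def\MCin{MC_{\infty}}
\def\La{\Lambda}
\def\qed{\hfill$\Box$\medskip}
\newcommand{\sub}[1]{\bigskip\noindent{\bf #1~:}\ }
\newcommand{\stat}[2]{\medskip\noindent{\bf #1.}\ {\it #2}\medskip}
\newcommand{\pf}[1]{\noindent{\it #1~:}\ }

\begin{document}
\baselineskip=16pt

\title{Commuting correspondences over a topological surface,\\
and the arithmetic points of the\\ commensurability Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a compact connected oriented surface of genus at least two, with
fundamental group $G$. Biswas, Nag and Sullivan \cite{BNS} attached to $X$ the
direct limit $\Tin(X)$ of the Teichm\"uller spaces of its finite coverings,
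and a group $\MCin(X)$ acting on it. An element of this {\it universal
commensurability mapping class group} is given by a homeomorphism between two
finite pointed coverings of $X$. Its orbits in $\Tin(X)$ are dense: that is
the Ehrenpreis conjecture, proved by Kahn and Markovic \cite{KM}.

The isotropy groups were determined by Biswas and Nag \cite{BN}. The stabilizer
of a Riemann surface is the commensurator of its Fuchsian group. By Margulis'
theorem \cite{Mar}, it is a finite extension of $G$ unless the surface is
arithmetic, in which case it is the dense group of Hecke correspondences. So
the Shimura curves, with all their Hecke correspondences, are present inside a
group that is defined by topology alone. In this paper we show how to
recognize them {\it without being given a complex structure}.

A double coset $GsG$ in $\MCin(X)$ amounts to a pair of finite unramified
coverings $p,q:Y\to X$, taken up to homotopy. By a {\it topological
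correspondence} we shall mean a nonempty finite union $S$ of double cosets
which is symmetric, $S=S^{-1}$. Its {\it degree} is the number of cosets $sG$
that it contains. It has {\it infinite order} if the degrees of the iterates
$S^n$ are unbounded. We say that $S$ and $T$ {\it commute} if
$$
ST\,=\,TS \qquad\hbox{and}\qquad \deg(ST)\,=\,\deg S\cdot\deg T\,. \leqno(1.1)
$$
This is the relation $T_mT_n=T_nT_m=T_{mn}$ between Hecke correspondences of
coprime levels. The condition on degrees says that the composite has no
multiple components; it discards pairs like $T=S$.

In general no complex structure on $X$ makes a topological correspondence
holomorphic. The equation $p^*x=q^*x$ has its unknown in $\T(X)$ but takes
place in the much larger space $\T(Y)$, and $q$ may be composed with any
mapping class of $Y$. Our main result, Theorem 5.1, says that the relation
(1.1) forces this overdetermined equation to have a solution, apart from two
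evident obstructions:

\medskip
{\it Let $S$ and $T$ be commuting topological correspondences of infinite
order. Suppose that they have no common invariant multicurve, and that they do
not virtually reduce to powers of one pseudo-Anosov map. Then there is a
unique complex structure on $X$ for which both are holomorphic. The resulting
Riemann surface is arithmetic, and $S$ and $T$ are Hecke correspondences.}
\medskip

We also describe the obstructed pairs, [Theorem 5.3]. If one cuts $X$ along a
maximal invariant multicurve, then each piece is arithmetic, or pseudo-Anosov,
or one of the two correspondences has finite order on it. In group theoretic
terms these results give an arithmeticity theorem in whose hypotheses no Lie
group, linear representation or invariant metric appears. A group acting
cocompactly on a product of two locally finite trees, with surface groups as
stabilizers, is virtually an arithmetic lattice in a product of real and
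$p$-adic groups, under natural irreducibility assumptions, [Corollary 5.5].

Let us relate this to earlier work. The statement has the form of Thurston's
topological characterization of rational maps \cite{DH}. The arithmeticity
theorems of Margulis \cite{Mar} and Caprace--Monod \cite{CM} start from a
group that already maps to a Lie group. Here the problem is to construct that
map, and Margulis' theorem is applied only at the last step. A group of
{\it uniformly} quasisymmetric circle homeomorphisms is conjugate to a
M\"obius group (Markovic \cite{Mk}), but we assume no bound on distortion.
The rigidity theorem of Farb--Masur \cite{FMas} concerns maps of higher rank
lattices to the mapping class group of a single surface, where the image is
finite. The arithmetic alternative appears only in the limit $\MCin$. For
restrictions on commensurations of other hyperbolic groups, see \cite{LMM} and
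\cite{LKM}.

The proof minimizes a Weil--Petersson energy. The idea that a harmonic map
from a product sends squares to parallelograms is due to
Gelander--Karlsson--Margulis \cite{GKM}; see also Monod \cite{Mo}. Our target
is infinite dimensional and incomplete. However, each surface group has a
finite dimensional fixed set in it, so the minimization is a finite dimensional
problem. The main work is to show that a minimizing sequence can degenerate
only along an invariant lamination, and to classify the groups that preserve
one. This is done in Sections 3 and 4. We use Wolpert's description of the
tangent cones at noded surfaces \cite{W3}, which he also applied to
combinatorial harmonic maps, and an adaptation of the ending measures of
Brock--Masur--Minsky \cite{BMM}. Ramified correspondences are not treated.

\section{The limit space $\Tin$ and its Weil--Petersson geometry}

Since we will have to cut along curves, from now on $X$ is any connected
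oriented surface of finite type, closed or punctured, with $\chi(X)<0$.

\sub{II.1. Lattices and laminations}
The group $\MCin=\MCin(X)$ consists of those virtual automorphisms of
$G=\pi_1(X)$ that are induced by orientation preserving homeomorphisms between
finite coverings. It contains $G$, and it acts faithfully on the circle at
infinity $S^1$ of the universal covering, \cite[III.3]{BN}.

A {\it lattice} will mean a subgroup $H\subset\MCin$, commensurable with $G$,
whose action on $S^1$ is topologically conjugate to that of a torsion free
Fuchsian group of finite covolume. We write $X_H$ for the corresponding
surface and $\chi(H)$ for its Euler characteristic. Conjugates and finite
intersections of lattices are lattices.

The Teichm\"uller space $\T(H)$ is the set of orientation preserving
homeomorphisms $\phi$ of $S^1$ such that $\phi H\phi^{-1}$ is Fuchsian, modulo
post-composition by M\"obius maps. The space $\Tin$ is the union of all the
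$\T(H)$, and $\MCin$ acts on it by $g[\phi]=[\phi g^{-1}]$. Thus $\T(H)$ is
the fixed set of $H$ in $\Tin$. If a lattice $N$ is normal in a subgroup
$\La\subset\MCin$, then $\La/N$ is a subgroup of the mapping class group of
$X_N$.

A {\it geodesic} is a pair of distinct points of $S^1$, and two geodesics
{\it cross} if the pairs are linked. A {\it lamination} is a nonempty closed
set of pairwise non-crossing geodesics which is invariant under some lattice
$H$ and projects to a compact subset of $X_H$. It is a {\it multicurve} if
the projection is a finite union of closed geodesics. A transverse measure is
regarded as a measure on the space of geodesics. For the standard facts on
laminations and mapping classes we refer to \cite{CB} and \cite{FM}.

\stat{Lemma 2.1}{Let $A\subset\MCin$ fix a point $x=[\phi]\in\Tin$, and
suppose that $A$ contains a lattice $H$ with infinite index. Then
$\phi A\phi^{-1}$ is dense in $PSL(2,\RR)$, the Fuchsian group
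$\phi H\phi^{-1}$ is arithmetic, and $x$ is the only fixed point of $A$ in
$\Tin$.}

\pf{Proof} The group $\phi A\phi^{-1}$ consists of M\"obius maps that
commensurate $\phi H\phi^{-1}$, as in \cite[Theorem 4.2]{BN}. It is not
discrete, because $H$ has infinite index. The Lie algebra of its closure is
normalized by a Zariski dense group, so the closure is $PSL(2,\RR)$. A
Fuchsian lattice with dense commensurator is arithmetic, by \cite{Mar}.

If $A$ also fixes $[\psi]$, then $\psi\phi^{-1}$ conjugates a dense subgroup
of $PSL(2,\RR)$ into $PSL(2,\RR)$. Passing to limits, it conjugates all of
$PSL(2,\RR)$ into itself. Hence it is a M\"obius map. \qed

\sub{II.2. The augmented limit space}
Divide the Weil--Petersson tensor of $\T(H)$ by $|\chi(H)|$. Let $d$ be the
resulting distance and $\Tb(H)$ the metric completion. We use the following
known facts.

\begin{itemize}
\item[(W1)] $\T(H)$ is a geodesically convex Riemannian manifold of negative
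sectional curvature. The length $\ell_\mu$ of a simple closed curve, and hence
of any compactly supported measured lamination $\mu$, is convex along its
geodesics \cite{W1}.

\item[(W2)] $\Tb(H)$ is a complete $CAT(0)$ space. It is the augmented
Teichm\"uller space: the union of $\T(H)$ and of countably many manifolds of
noded surfaces, one stratum for each multicurve $\sigma$. A geodesic segment
that starts in $\T(H)$ stays in $\T(H)$, except perhaps for its last point
\cite{DW}, \cite{W2}. The distance from $x$ to the closure of the stratum of
$\sigma$ is at most a constant times $\ell_\sigma(x)^{1/2}$, \cite{W3}.

\item[(W3)] At a point of the stratum of $\sigma$, the Alexandrov tangent cone
is identified, with its inner product, with the product of the orthant
$\RR_{\geq0}^{\sigma}$ and the tangent space of the stratum. The coordinate of
a geodesic indexed by $\alpha\in\sigma$ is a positive multiple of the initial
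derivative of $\ell_\alpha^{1/2}$. If this coordinate is zero, then
$\ell_\alpha$ vanishes along the whole geodesic, \cite[Theorem 4.18]{W3}.
\end{itemize}

If $N$ is a normal subgroup of finite index in $H$, then $\T(H)$ is the fixed
set of the finite isometry group $H/N$ in $\T(N)$, so it is convex. With our
normalization the inclusion is isometric. It follows that every inclusion of
lattices $H'\subset H$ gives an isometric embedding
$\Tb(H)\subset\Tb(H')$. The curves pinched upstairs are exactly the preimages
of those pinched downstairs. We put
$$
\Tbin\,=\,\bigcup_H\,\Tb(H)\,. \leqno(2.2)
$$
This is a $CAT(0)$ space on which $\MCin$ acts by isometries, and any finite
subset of it lies in one $\Tb(H)$. Each point $x$ has a set of {\it nodes}
$\nu(x)$, which is empty if $x\in\Tin$ and is a multicurve otherwise. Clearly
$\nu(gx)=g\nu(x)$.

By a {\it line} we mean a maximal geodesic of some $\T(H)$. It is isometric to
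an open interval. Since $\T(H)$ is closed and totally geodesic in $\T(H')$, a
line remains maximal in $\T(H')$. So two distinct points of $\Tin$ lie on
exactly one line.

\stat{Lemma 2.3}{Let $c,c':[0,1]\to\Tin$ be nonconstant geodesics such that
$d(c(t),c'(t))$ is a positive constant. Then $c$ and $c'$ lie on one line.}

\pf{Proof} Work in a single $\T(H)$. The segments $[c(t),c'(t)]$ lie in
$\T(H)$ and vary smoothly, as there are no conjugate points. Let $J$ be the
normal part of their variation field at $t=1/2$. The second variation of
length is $\int(|J'|^2-K|J|^2)$, with $K<0$, and it is zero. Hence $J=0$. So
both $c$ and $c'$ are tangent to the segment $[c(1/2),c'(1/2)]$. \qed

\sub{II.3. Barycenters}
The {\it barycenter} $b(y)$ of a finite family $y=(y_1,\dots,y_n)$ in $\Tbin$
is the unique point minimizing $\sum d(\cdot,y_i)^2$. It exists in any
$\Tb(H)$ containing the family. It does not depend on $H$, because nearest
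point projection onto a complete convex subset does not increase distances. We
have the contraction property, \cite[Theorem 6.3]{St},
$$
d(b(y),b(z))^2\,\leq\,\frac1n\sum_i d(y_i,z_i)^2\,. \leqno(2.4)
$$

\stat{Lemma 2.5}{{\rm(a)} Every node of $b(y)$ is a node of each $y_i$.

{\rm(b)} The fixed set of a lattice $H$ in $\Tbin$ is $\Tb(H)$.}

\pf{Proof} (a) Let $u_i$ be the initial velocity of the geodesic from $b(y)$
to $y_i$, parametrized by $[0,1]$. By (W3) we may regard the $u_i$ as vectors
in a Euclidean space. The first variation formula \cite[II.3.6]{BH}, applied
in the direction $u_j$, gives $\sum_i\langle u_j,u_i\rangle\leq0$. Summing
over $j$, we get $\sum u_i=0$. If $\alpha$ is a node of $b(y)$, the
$\alpha$-coordinates of the $u_i$ are non-negative. So they all vanish, and by
(W3) $\alpha$ is a node of each $y_i$.

(b) Let $x$ be fixed by $H$. Then $x\in\Tb(N)$ for some $N$ normal of finite
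index in $H$. For $z\in\T(N)$, the barycenter of the finite orbit $Hz$ is
fixed by $H$ and has no nodes, so it lies in $\T(H)$. By (2.4) its distance
from $x$ is at most $d(z,x)$. Now let $z$ tend to $x$. \qed

\section{Subgroups of $\MCin$ that preserve a lamination}

\sub{III.1. The lamination of a Weil--Petersson ray}
A {\it ray} is a geodesic $r:[0,\infty)\to\T(H)$ of constant positive speed,
for some lattice $H$. Two rays are {\it asymptotic} if $d(r(t),r'(t))$ is
bounded.

\stat{Proposition 3.1}{Let $r$ be a ray. There is a lamination that is
preserved by every $g\in\MCin$ for which $gr$ is asymptotic to $r$.}

\pf{Proof} Let $B(r)$ be the set of nonzero compactly supported measured
laminations $\mu$, on all the finite coverings of $X_H$, such that $\ell_\mu$
is bounded along $r$. Passing to a further covering multiplies $\ell_\mu$ by
the degree. So $B(r)$ is a well defined set of measures on the space of
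geodesics, and $B(gr)=gB(r)$.

The set $B(r)$ depends only on the asymptote class of $r$. Indeed, let $r'$ be
asymptotic to $r$, and pass to a covering on which $r$, $r'$ and $\mu\in B(r)$
are all defined. By (W1), $\ell_\mu$ is bounded on the segments
$[r'(0),r(t)]$, uniformly in $t$. These segments converge pointwise to $r'$,
\cite[II.8.3]{BH}. Hence $\mu\in B(r')$.

Let $B_0$ consist of those members of $B(r)$ none of whose leaves crosses a
leaf of any member of $B(r)$. We claim that $B_0$ is nonempty. By Bers'
theorem, the surface $r(n)$ has a pants decomposition $P_n$ of length at most
a constant $L$. The stratum of a pants decomposition is a single point, and
$d(r(0),r(n))\to\infty$. So by (W2) a given decomposition occurs for only
finitely many $n$. We can therefore choose $\alpha_n\in P_n$ with
$a_n=\ell_{\alpha_n}(r(0))\to\infty$. After passing to a subsequence,
$\mu_n=\alpha_n/a_n$ converges to a nonzero measured lamination $\mu_0$ on
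$X_H$.

For large $n$ the length of $\mu_n$ is at most $1$ at both $r(0)$ and $r(n)$,
hence on the whole segment between them. Thus $\mu_0\in B(r)$. Now take any
$\mu\in B(r)$, defined on a covering $Y$. At $r(n)$ the curve $\alpha_n$ has
an embedded collar of some width $w>0$ depending only on $L$, and so does its
preimage in $Y$. Therefore, computing intersection numbers in $Y$,
$$
i(\mu_n,\mu)\,\leq\,\frac{\ell_\mu(r(n))}{w\,a_n}\,\longrightarrow\,0\,.
$$
So $i(\mu_0,\mu)=0$, which proves that $\mu_0\in B_0$.

Let $\lambda$ be the closure of the set of all leaves of members of $B_0$. It
consists of pairwise non-crossing geodesics. It is preserved by every $g$ as
in the statement, and in particular by $H$. A leaf of a member of $B_0$ thus
projects to a simple geodesic of $X_H$ that does not run into a cusp. Such a
geodesic avoids the standard cusp neighborhoods. Hence $\lambda$ has compact
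projection, and it is a lamination. \qed

\sub{III.2. Invariant laminations without invariant multicurves}
We say that $\La\subset\MCin$ is of {\it pseudo-Anosov type} if it has a
normal subgroup $N$ which is a lattice, such that a pseudo-Anosov mapping
class of $X_N$ generates a subgroup of finite index in $\La/N$.

\medskip\noindent
{\it Remark 3.2~:} Suppose that a lattice $N$ is normal in $\La$, that $\La/N$
is infinite and virtually cyclic, and that $\La$ preserves no multicurve. Then
$\La$ is of pseudo-Anosov type. Indeed, $\La/N$ has an infinite cyclic normal
subgroup. If its generator were not pseudo-Anosov, its canonical reduction
system would be an invariant multicurve.

\stat{Theorem 3.3}{Let $\La\subset\MCin$ be a finitely generated group
containing a lattice $H$. Suppose that $\La$ preserves a lamination, but no
multicurve. Then either $H$ has finite index in $\La$, or $\La$ is of
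pseudo-Anosov type.}

The proof needs a lemma. Recall that a minimal lamination of $X_H$ is
{\it filling} if its complementary regions are ideal polygons, possibly once
punctured. The lift of a minimal filling lamination to a finite covering is
again minimal and filling.

\stat{Lemma 3.4}{Let $\lambda$ be a minimal filling lamination of $X_H$, with
a nonzero transverse measure $\mu$. Then $H$ has finite index in the group
$\{g\in\MCin: g_*\mu=\mu\}$.}

\pf{Proof of Lemma 3.4} The group $H$ has finitely many orbits of oriented
boundary leaves. So it is enough to prove that if $g$ preserves $\mu$ and
fixes both ends of a boundary leaf $\beta$, then $g=1$.

The leaves near $\beta$ all lie on one side of it and meet a short
transversal, so they are linearly ordered. The measure $\mu$ has full support.
Hence a non-boundary leaf $b$ near $\beta$ is determined by the measure of the
set of leaves separating it from $\beta$. It follows that $gb=b$. By
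continuity, $g$ fixes both ends of every leaf in a neighborhood $O$ of $\beta$
in $\lambda$.

Put $H'=H\cap g^{-1}Hg$. For $k\in H'$, the map $g$ agrees on the ends of the
leaves of $kO$ with the element $gkg^{-1}k^{-1}$ of $H$. The sets $kO$ cover
$\lambda$, by minimality in $X_{H'}$. No nontrivial element of $H$ fixes an
end of a leaf. So for every leaf $b$ there is a unique $c(b)\in H$ that agrees
with $g$ on the ends of $b$, and the function $c$ is locally constant.

Consecutive sides of a complementary region share an end, so $c$ takes one
value on all the sides of that region. Thus $c$ extends to a locally constant
function on the hyperbolic plane. Therefore $c\equiv1$, and $g$ fixes a dense
subset of $S^1$. \qed

\pf{Proof of Theorem 3.3} We first reduce to a minimal filling lamination. The
union $\lambda$ of the minimal components of the invariant lamination is the
union of the supports of its transverse measures. This does not depend on the
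lattice used, so $\lambda$ is $\La$-invariant. It has no closed leaves, since
they would form an invariant multicurve.

Let $\cal C$ be the set of axes of hyperbolic elements of $H$ that cross no
leaf of $\lambda$. This set is also $\La$-invariant. If $\lambda$ is not
minimal and filling, the subsurface filled by one of its components has a
closed boundary geodesic. Any closed geodesic crossing this one must cross
$\lambda$. So some members of $\cal C$ cross no member of $\cal C$, and these
form an invariant multicurve. Consequently $\lambda$ is minimal and filling.

Choose a symmetric finite union of $H$-double cosets
$R=s_1H\sqcup\dots\sqcup s_nH$ that generates $\La$. The operator
$\mu\mapsto\sum(s_i)_*\mu$ preserves the finite dimensional cone of
$H$-invariant transverse measures on $\lambda$, and it kills no nonzero
measure. By Brouwer's theorem it has an eigenvector $\mu$ in this cone, with
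eigenvalue $\kappa>0$. Since $R$ is symmetric,
$$
\kappa^{-1}\mu\,\leq\,s_*\mu\,\leq\,\kappa\mu\qquad\hbox{for all } s\in R\,.
\leqno(3.5)
$$

Let $x_t$ be a {\it Teichm\"uller} geodesic ray in $\T(H)$ with vertical
foliation $\mu$, \cite{HM}. Then $sx_t$ is a Teichm\"uller ray with vertical
foliation $s_*\mu$. A theorem of Ivanov (\cite{Iv}; see also
\cite[Section 1]{LM}) says that two Teichm\"uller rays stay at bounded
distance if their vertical foliations are minimal, topologically equivalent
and mutually absolutely continuous. Apply it on the coverings belonging to the
lattices $H\cap s_iHs_i^{-1}$. By (3.5), there is $D$ such that the
Teichm\"uller distance from $x_t$ to $sx_t$ is at most $D$, for all $s\in R$
and $t\geq0$.

We claim that the systole of $x_t$ is bounded below. For an axis $\alpha$, let
$\ell_t(\alpha)$ be the length at $x_t$ of the corresponding primitive closed
geodesic of $X_H$. Let $m\geq2$ bound the indices $[H:H\cap s^{-1}Hs]$ for
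$s\in R$. If $\gamma\in H$ has axis $\alpha$, then $s\gamma^js^{-1}\in H$ for
some $1\leq j\leq m$. A $K$-quasiconformal map changes lengths by a factor of
at most $K$. Hence
$$
\ell_t(s\alpha)\,\leq\,A\,\ell_t(\alpha)\,,\qquad A=me^{2D}\,. \leqno(3.6)
$$
Choose $\epsilon$ so that the primitive closed geodesics shorter than
$\epsilon$ are simple and disjoint. Their number is then at most
$k=\dim_{\mathbb C}\T(H)$. Suppose that the systole of some $x_t$ is less than
$\epsilon A^{-k-1}$. One of the $k+1$ intervals
$[\epsilon A^{-j-1},\epsilon A^{-j})$, $0\leq j\leq k$, contains no value of
$\ell_t$. By (3.6), the axes with $\ell_t<\epsilon A^{-j-1}$ then form a
multicurve preserved by $R$, and hence by $\La$. This contradiction proves the
claim.

The lift of $x_t$ to any finite covering therefore stays in a compact subset
of moduli space. By Masur's criterion \cite{Mas}, the vertical foliation of
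such a ray is uniquely ergodic. So $\lambda$ is uniquely ergodic on
{\it every} finite covering of $X_H$. It follows that $g_*\mu=\theta(g)\mu$
for a homomorphism $\theta:\La\to\RR_{>0}$.

By Lemma 3.4, $H$ has finite index in $\ker\theta$. Since $\ker\theta$ is
finitely generated, $H$ contains a characteristic subgroup $N$ of finite index
in $\ker\theta$. This $N$ is normal in $\La$. An element with $\theta(g)\ne1$
is pseudo-Anosov on $X_N$, with dilatation $\theta(g)^{\pm1}$. On a fixed
surface dilatations are bounded away from $1$. Hence $\theta(\La)$ is trivial
or infinite cyclic, and Remark 3.2 finishes the proof. \qed

\section{Harmonic maps of square systems into $\Tin$}

\sub{IV.1. Square systems}
The following notion covers commuting correspondences, their restrictions to
subsurfaces, and actions on products of trees. A {\it square system} over $X$
consists of a group $\La$, a homomorphism $\rho:\La\to\MCin(X)$, a $\La$-set
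$V$, and two $\La$-invariant symmetric relations $S$ and $T$ on $V$, such
that:

\begin{itemize}
\item[(i)] $\La$ has finitely many orbits on $V$, and $\rho$ maps each
stabilizer $G_v$ isomorphically onto a lattice;
\item[(ii)] the sets of neighbors $S(v)$ and $T(v)$ are finite and nonempty,
and the graph $(V,S\cup T)$ is connected;
\item[(iii)] for $v'\in S(v)$ and $w\in T(v)$, the set $T(v')\cap S(w)$ has
exactly one element $w'$.
\end{itemize}

Conditions (i) and (ii) imply that $\La$ is finitely generated and that the
$G_v$ are commensurable. We identify $G_v$ with its image, and let $\La$ act
on $\Tbin$ through $\rho$.

A quadruple $(v,v',w,w')$ as in (iii) is called a {\it square}. For a fixed
$S$-edge $(v,v')$, the map $w\mapsto w'$ is a bijection from $T(v)$ to
$T(v')$, its inverse being given by (iii) at $v'$. In this way a $T$-edge, or
a $T$-path, can be {\it transported} along any $S$-path, and vice versa. Also,
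any path can be rearranged, keeping its ends, so that the $S$-edges come
first. Hence every $S$-component of $V$ meets every $T$-component.

We say that $S$ has {\it finite order} in the system if, for each
$S$-component $\Sigma$ and $v\in\Sigma$, the lattice $G_v$ has finite index in
the image under $\rho$ of the stabilizer $\La_\Sigma$. The same applies to
$T$. The aim of this section is the following result.

\stat{Theorem 4.1}{Consider a square system in which $\rho(\La)$ preserves no
multicurve. Then at least one of the following holds:

{\rm(a)} $S$ or $T$ has finite order;

{\rm(b)} $\rho(\La)$ is of pseudo-Anosov type;

{\rm(c)} $\rho(\La)$ fixes a point of $\Tin$, and contains the lattices $G_v$
with infinite index.}

\sub{IV.2. The energy and its minimum}
Let $Q$ be the set of squares. For a $\La$-invariant function $F$ on $Q$, put
$$
\int_Q F\,=\sum_{q\in\La\backslash Q}|\chi(\La_q)|\,F(q)
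\,=\sum_{v\in\La\backslash V}|\chi(G_v)|
\sum_{v'\in S(v)}\ \sum_{w\in T(v)}F(v,v',w,w')\,. \leqno(4.2)
$$
The two finite sums agree because Euler characteristic is multiplicative in
the index. The first expression shows that the integral is invariant under the
two reflections of a square, which send $(v,v',w,w')$ to $(v',v,w',w)$ and to
$(w,w',v,v')$.

Let $\cal F$ be the space of equivariant maps $f:V\to\Tbin$. By Lemma 2.5(b),
$$
{\cal F}\,=\prod_{v\in\La\backslash V}\Tb(G_v)\,,
$$
which is a complete $CAT(0)$ space. Define
$$
E_S(f)=\int_Q d(fv,fv')^2\,,\qquad E_T(f)=\int_Q d(fv,fw)^2\,,\qquad
E=E_S+E_T\,.
$$
These functions are continuous and convex, and $\sqrt E$ is Lipschitz.

Given $f$, let $m(v,w)$ denote the midpoint of $[fv,fw]$. For any
$h\in\cal F$, the triangle inequality and the reflection symmetry give
$$
E_T(h)\,\leq\,4\int_Q d(hv,m(v,w))^2\,,\qquad
E_S(h)\,\leq\,4\int_Q d(hv,m(v,v'))^2\,. \leqno(4.3)
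$$
Both are equalities for $h=f$.

\stat{Proposition 4.4}{If $\rho(\La)$ preserves no lamination, then $E$
attains its minimum on $\cal F$, and every minimizer takes its values in
$\Tin$.}

\pf{Proof} By (W2), $\cal F$ is a countable union of manifolds of bounded
dimension. By the countable sum theorem, its compact subsets have bounded
topological dimension. Thus $\cal F$ has finite geometric dimension \cite{Kl}.
In a complete $CAT(0)$ space of finite dimension, a decreasing family of
nonempty closed convex sets has a common point, either in the space or in its
visual boundary, \cite[Theorem 1.1]{CL}.

Suppose that the infimum of $E$ is not attained. Applying this theorem to the
sublevel sets, we find a geodesic ray in $\cal F$ on which $E$ is bounded.
Replace it by the asymptotic ray $f_t$ issuing from a map with values in
$\Tin$. Then $E(f_t)$ is still bounded. Each path $t\mapsto f_t(v)$ is a
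geodesic of constant speed, and it stays in $\T(G_v)$ by (W2). Since the
energy is bounded and $V$ is connected, any two of these paths remain at
bounded distance. So they have the same speed, which must be positive. Hence
$r(t)=f_t(v)$ is a ray, and $gr(t)=f_t(gv)$ is asymptotic to it for every
$g\in\La$. Proposition 3.1 now gives an invariant lamination, contrary to
hypothesis.

So let $f$ be a minimizer. Let $hv$ be the barycenter of the family of all the
points $m(v,v')$ and $m(v,w)$, listed once for each square with first vertex
$v$. The map $h$ is equivariant. If $h\neq f$, then (4.2) and (4.3) give
$E(h)<E(f)$. Therefore $h=f$. Applying Lemma 2.5(a) twice, we obtain
$$
\nu(fv)\,\subset\,\nu(m(v,u))\,\subset\,\nu(fu)
$$
for every neighbor $u$ of $v$. So $\nu(fv)$ is independent of $v$. It is
therefore $\La$-invariant, and hence empty. \qed

\sub{IV.3. Squares go to parallelograms}
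The next lemma is the analogue, in our setting, of the splitting argument of
\cite{GKM}.

\stat{Lemma 4.5}{Let $f$ be a minimizer of $E$ with values in $\Tin$. For
every square,
$$
d(fv,fv')=d(fw,fw')\qquad\hbox{and}\qquad d(fv,fw)=d(fv',fw')\,.
$$
If both of these numbers are positive, the four points lie on a line.}

\pf{Proof} This time we average in the $T$-direction only. Let $hv$ be the
barycenter of the points $m(v,w)$, $w\in T(v)$. By (4.2), (4.3) and the
definition of the barycenter, $E_T(h)\leq E_T(f)$.

For an $S$-edge $(v,v')$, match $T(v)$ with $T(v')$ by transport and apply
(2.4). Using also the convexity of distance, we get
\begin{align*}
E_S(h)\,&\leq\,\int_Q d\big(m(v,w),m(v',w')\big)^2
\,\leq\,\int_Q\Big(\frac{d(fv,fv')+d(fw,fw')}2\Big)^2\\
&\leq\,\int_Q\frac{d(fv,fv')^2+d(fw,fw')^2}2\,=\,E_S(f)\,.
\end{align*}
Since $f$ is a minimizer, equality holds throughout. Thus on every square
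$$
d(fv,fv')\,=\,d(m(v,w),m(v',w'))\,=\,d(fw,fw')\,.
$$
The distance between the parametrized segments $[fv,fw]$ and $[fv',fw']$ is a
convex function on $[0,1]$ with equal values at $0$, $1/2$ and $1$. So it is
constant. Interchanging $S$ and $T$ gives the second equality of the lemma.
The last assertion now follows from Lemma 2.3. \qed

\pf{Proof of Theorem 4.1} If $\rho(\La)$ preserves a lamination, Theorem 3.3
gives (a) or (b). Otherwise, let $f$ be a minimizer, as in Proposition 4.4.
Call an edge {\it collapsed} if its two ends have the same image. By Lemma 4.5
this property is preserved by transport.

\smallskip\noindent
{\it First case: some $S$-edge and some $T$-edge are not collapsed.} Transport
the first along its $T$-component and the second along its $S$-component.
These components meet, so we may assume that the two edges have a common
vertex $v_0$. By Lemma 4.5 their images lie on one line $L$.

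We claim that $f(V)\subset L$. Transport the $T$-edge along an $S$-path from
$v_0$. At each step its image is either unchanged, or is collinear with the
previous image. So the $S$-component of $v_0$ maps into $L$. Similarly, so
does the $T$-component of $v_0$. Any other vertex is the far corner of a
rectangular grid of squares whose two sides at $v_0$ lie in these components.
If three corners of a square map into $L$, then by Lemma 4.5 so does the
fourth. The claim follows by induction over the grid.

Since $f(V)$ is invariant and has more than one point, $\rho(\La)$ preserves
$L$. The kernel $K$ of its action on $L$ contains a subgroup of index at most
two in $G_{v_0}$. As $K$ has more than one fixed point, Lemma 2.1 shows that
this lattice has finite index in $K$. So it contains a characteristic subgroup
$N$ of finite index in $K$, and $N$ is normal in $\rho(\La)$. The group
$\rho(\La)/N$ acts properly on $\T(N)$, and hence on the interval $L$. It is
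therefore virtually cyclic. If it is finite we have (a), and otherwise Remark
3.2 gives (b).

\smallskip\noindent
{\it Remaining case: all the $T$-edges, say, are collapsed.} Then $f$ takes a
single value $f(\Theta)$ on each $T$-component $\Theta$, and $\La_\Theta$
fixes this value. Suppose that (a) fails. Then for some $\Theta$ the group
$\rho(\La_\Theta)$ contains a lattice with infinite index.

Let $\Theta'$ be any other $T$-component. It is joined to $\Theta$ by an
$S$-path, with $n$ edges say. By transport, such a path can be made to start
at a fixed vertex of $\Theta$. So only finitely many $T$-components are joined
to $\Theta$ by an $S$-path with $n$ edges, and $\La_\Theta$ permutes them.
Hence $\La_\Theta\cap\La_{\Theta'}$ has finite index in $\La_\Theta$. Its
image under $\rho$ still contains a lattice with infinite index, and it fixes
both $f(\Theta)$ and $f(\Theta')$. By Lemma 2.1 these points coincide. Thus
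$f$ is constant, and we have (c). \qed

\section{Unobstructed commuting correspondences are arithmetic}

\sub{V.1. The realization theorem}
A topological correspondence $S$ is {\it holomorphic} for $x\in\T(X)$ if every
$s\in S$ fixes $x$. By \cite[IV.2]{BN}, this means that each component
$p,q:Y\to X$ of $S$ is homotopic to a pair of holomorphic coverings of the
Riemann surface $x$.

\stat{Theorem 5.1}{Let $S$ and $T$ be topological correspondences of infinite
order on $X$ that commute in the sense of {\rm(1.1)}. Let $\La\subset\MCin(X)$
be the group that they generate. Then exactly one of the following holds:

{\rm(a)} $\La$ preserves a multicurve;

{\rm(b)} $\La$ is of pseudo-Anosov type;

{\rm(c)} there is a point $x\in\T(X)$ for which $S$ and $T$ are holomorphic.

\noindent In case {\rm(c)} the point $x$ is unique, and its Fuchsian group is
arithmetic. If $B$ is the associated quaternion algebra, over the totally real
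field $k$, then $\La$ is commensurable with the image of the group of norm one
$\Pi$-units of an order of $B$, for a finite set $\Pi$ of primes of $k$.}

The last assertion rests on a well known lemma, which goes back to
Venkataramana (see \cite{LZ}). We include the short argument.

\stat{Lemma 5.2}{A finitely generated group $\La$, lying between an arithmetic
Fuchsian group and its commensurator, is commensurable with a group of
$\Pi$-units as above.}

\pf{Proof of Lemma 5.2} The commensurator is contained in $B^*/k^*$,
\cite{MR}. The reduced norm has finite image on $\La$ modulo squares. So a
subgroup of finite index is the image of a finitely generated group $\La_1$ in
the norm one group $B^1$. We may take $\La_1$ to contain a subgroup of finite
index in ${\cal O}^1$, for an order $\cal O$.

By strong approximation, the closure $M$ of $\La_1$ in the finite adelic
points of $B^1$ is open. Let $\Pi$ be the finite set of primes at which
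$\La_1$ is unbounded. For $\wp\in\Pi$, the projection of $M$ to $SL(2,k_\wp)$
is open and unbounded, hence is everything. Then $M\cap SL(2,k_\wp)$ is an
open normal subgroup, hence is also everything. Thus $M$ is the product of the
groups $SL(2,k_\wp)$, $\wp\in\Pi$, with a compact open subgroup away from
$\Pi$. So $\Delta=B^1\cap M$ is commensurable with the group of $\Pi$-units.
Since $\La_1$ is dense in $M$, we have
$\Delta=\La_1\cdot(\Delta\cap{\cal O}^1)$. Hence $\La_1$ has finite index in
$\Delta$. \qed

\pf{Proof of Theorem 5.1} Note that $G\subset SS\subset\La$. Put $V=\La/G$.
Join $gG$ to $hG$ by an $S$-edge if $g^{-1}h\in S$, and by a $T$-edge if
$g^{-1}h\in T$. Let $\rho$ be the inclusion. Conditions (i) and (ii) of IV.1
are clear.

Let $v'\in S(v)$ and $w\in T(v)$. Since $ST=TS$, one can go from $v'$ to $w$
by a $T$-edge followed by an $S$-edge. There are $\deg T\cdot\deg S$ paths of
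this kind from $v'$, and by (1.1) they have that many endpoints. So the path
to $w$ is unique, which is condition (iii).

The stabilizer of the $S$-component of the base vertex is the group generated
by $S$. It contains $G$ with infinite index, because the degrees of the $S^n$
are unbounded. The same holds for $T$. So alternative (a) of Theorem 4.1 is
excluded, and that theorem gives one of our three cases. Here a fixed point of
$\La$ is fixed by $G$, so it lies in $\T(X)$. Lemmas 2.1 and 5.2 give the
assertions about case (c).

Finally, the cases are exclusive. A pseudo-Anosov class preserves no
multicurve, and a dense subgroup of $PSL(2,\RR)$ neither preserves a
multicurve nor normalizes a lattice. \qed

\noindent
{\it Remarks~:} Case (b) occurs: take $S=G\phi\cup G\phi^{-1}$ and
$T=G\phi^3\cup G\phi^{-3}$, with $\phi$ pseudo-Anosov. In that case
$\deg S^n$ grows at most linearly. So a correspondence of faster growth, with
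no invariant multicurve, commutes with another one of infinite order only if
it is a Hecke correspondence.

There are only finitely many arithmetic surfaces of each topological type
\cite{MR}. Hence, up to conjugation by mapping classes of $X$, all the pairs
that avoid (a) and (b) lie in finitely many of the isotropy groups
${\rm ComAut}$ of \cite{BN}.

\sub{V.2. The obstructed pairs}
Let $S$ and $T$ be any commuting topological correspondences, generating
$\La$. Choose a maximal $\La$-invariant multicurve $C$, allowing
$C=\emptyset$. Let $P$ be a component of the complement of $C$ in $X$, viewed
as a punctured surface. Let $\widetilde P$ be a lift of $P$ to the universal
covering, and $\La_P$ its stabilizer in $\La$.

An element of $\La_P$ is induced by a homeomorphism between finite coverings
of $X$. After an isotopy this homeomorphism respects the preimages of $C$, and
it restricts to a homeomorphism between finite coverings of $P$. This defines
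a homomorphism $\rho_P:\La_P\to\MCin(P)$.

\stat{Theorem 5.3}{For each piece $P$, the data $(\La_P,\rho_P,\La/G,S,T)$
form a square system over $P$, and at least one of the following holds:

{\rm(a)} $S$ or $T$ has finite order in this system;

{\rm(b)} $\rho_P(\La_P)$ is of pseudo-Anosov type;

{\rm(c)} $P$ has a unique complete hyperbolic structure of finite area that is
fixed by $\rho_P(\La_P)$, and this structure is arithmetic.

\noindent If $C\ne\emptyset$, the pieces of type {\rm(c)} are commensurable
with the modular curve.}

\pf{Proof} The orbits of $\La_P$ on $\La/G$ correspond to the orbits of $G$ on
$\La\widetilde P$. These are finite in number, because $X$ has finitely many
pieces. The stabilizer of $gG$ in $\La_P$ is the conjugate by $g$ of the
fundamental group of the piece covered by $g^{-1}\widetilde P$. That piece has
a finite covering in common with $P$, by way of $g$. So $\rho_P$ maps the
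stabilizer isomorphically onto a lattice of $\MCin(P)$. Conditions (ii) and
(iii) were checked in the proof of Theorem 5.1.

Suppose that $\rho_P(\La_P)$ preserved a multicurve of $P$. Its leaves would
be axes in the interior of $\widetilde P$. Their $\La$-translates would be
pairwise disjoint and disjoint from $C$, contradicting maximality. So Theorem
4.1 and Lemma 2.1 apply. Finally, a non-cocompact arithmetic Fuchsian group is
commensurable with a conjugate of $PSL(2,\ZZ)$, \cite{MR}. \qed

\noindent
{\it Example 5.4~:} Modular pieces do occur inside closed surfaces. Let $D$ be
the double of the Borel--Serre bordification of the upper half plane. The
group $PGL^+(2,\QQ)$ acts on $D$ by homeomorphisms, and
$X=\Gamma(2)\backslash D$ is a closed surface of genus two. The lifts of these
homeomorphisms to the universal covering of $D$ form a subgroup of $\MCin(X)$.
In it, the preimages of the classical double cosets $T_p$ and $T_q$ of
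$\Gamma(2)$, for distinct odd primes $p$ and $q$, are commuting
correspondences of infinite order. They preserve the three curves along which
$X$ was doubled. So they are holomorphic for no complex structure on $X$,
although they are so on the noded surface obtained by pinching those curves.

\sub{V.3. Groups acting on a product of two trees}
We end with a form of the result whose hypotheses are purely group theoretic.

\stat{Corollary 5.5}{Let a group $\La$ act on two locally finite trees, with
finitely many orbits on the set $V$ of vertices of their product. Assume that
the stabilizers of the points of $V$ are fundamental groups of closed
orientable surfaces of genus at least two, and let $G$ be one of them. Suppose
that:

{\rm(1)} $G$ has infinite image in the automorphism group of each tree;

{\rm(2)} no nontrivial element of $\La$ centralizes a subgroup of finite index
in $G$;

{\rm(3)} no infinite cyclic subgroup of $G$ has a commensurator in $\La$ with
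finitely many orbits on $V$.

\noindent Then a subgroup of finite index in $\La$ is isomorphic to an
irreducible arithmetic lattice in
$PSL(2,\RR)\times\prod_{\wp\in\Pi}PSL(2,k_\wp)$, for a totally real field $k$
and a nonempty finite set $\Pi$ of primes.}

\pf{Proof} By local finiteness, $\La$ commensurates $G$. Conjugation therefore
maps $\La$ to the virtual automorphism group of $G$, and this map is injective
by (2). Replacing $\La$ by a subgroup of index at most two, which contains all
the stabilizers, we may assume that $\La\subset\MCin$. The edges of the two
trees make $V$ a square system, and we apply Theorem 4.1.

If $\La$ preserved a multicurve, the stabilizer of one of its leaves would
commensurate a cyclic subgroup of $G$. It would also have finitely many orbits
on $V$, because each $G_v$ has finitely many orbits of leaves. This
contradicts (3).

The components of $S$ and $T$ are copies of the two trees, and each is acted
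on by its stabilizer with finitely many orbits. If $S$ or $T$ had finite
order, the corresponding tree would be finite, contradicting (1).

If $\La$ were of pseudo-Anosov type, some subgroup $N$ of finite index in $G$
would be normal in $\La$. Then $N$ would fix every point of a $\La$-orbit in
$V$, so all its orbits would have bounded size. A finitely generated group
with this property acts through a finite quotient. This again contradicts (1).

So $\La$ fixes a point of $\Tin$ and contains $G$ with infinite index. Lemmas
2.1 and 5.2 complete the proof. \qed

\noindent{\small AMS Subject Classification: 32G15, 30F60, 20H10, 57K20}

\end{document}
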